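\documentclass{article}
\usepackage{amsmath, amsthm, amssymb, latexsym, url}

\begin{document}

\def\aec{{\mathcal K}}
\def\monst{{\mathfrak C}}
\def\amb{{\mathfrak M}}
\def\wa{{\mathfrak A}}
\def\wb{{\mathfrak B}}
\def\ksst{\prec_{\aec}}
\def\lsn{\mathrm{LS}(\aec)}
\def\EM{\mathrm{EM}}
\def\restr{\upharpoonright}
\def\pf{\noindent{\bf Proof:} }
\def\epf{\hspace{3 mm}$\Box$\medskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}

\title{\Large STABILITY AND CATEGORICITY TRANSFER WITHOUT TAMENESS FOR ABSTRACT ELEMENTARY CLASSES WITH AMALGAMATION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove in ZFC that an abstract elementary class with amalgamation and arbitrarily large models that is categorical in some $\lambda\geq\lsn^{+\omega}$ is categorical in every cardinal from $\min(\lambda,\beth_{(2^{\lsn})^+})$ on. In particular, Shelah's categoricity conjecture holds for classes with amalgamation, with the Hanf number as threshold. This was previously known under the weak generalized continuum hypothesis. The main step is an upward stability transfer theorem in which tameness is not assumed: if the Ehrenfeucht--Mostowski models of a single size $\lambda\geq\lsn^{+\omega}$ are saturated, then the class is stable in every cardinal and weakly $\lsn$-tame. The bound $\lsn^{+\omega}$ is optimal.
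\end{abstract}

\section{\large\textnormal{INTRODUCTION}}\label{intro}

The proof of Morley's theorem has two halves. Categoricity in one uncountable cardinal gives stability in all cardinals, and stability supplies the tools with which categoricity is then transferred. Much of the work on Shelah's abstract elementary classes (AECs) aims to recover these two steps in the absence of compactness. The standard test problem is Shelah's categoricity conjecture: an AEC $\aec$ that is categorical in some cardinal at or above the Hanf number $H=\beth_{(2^{\lsn})^+}$ should be categorical in all such cardinals.

Even for classes with amalgamation, upward transfer has usually required tameness, the assumption that Galois types are determined by their restrictions to small models. Under this assumption Grossberg and VanDieren transfer stability \cite{grva} and categoricity from a successor \cite{grvacat}. Baldwin, Kueker and VanDieren \cite{bkv} and Lieberman \cite{lie} prove further stability transfer theorems, the latter by means of Morley-like ranks, and Vasey \cite{vastab} describes the eventual stability spectrum under the singular cardinal hypothesis. As Lieberman observed, nothing comparable was available for classes that are not tame. The Hart--Shelah examples \cite{hash}, as analyzed in \cite{bakol}, show where the difficulty lies. For each $n$ there is a class with countable L\"owenheim--Skolem number, amalgamation and arbitrarily large models that is categorical up to $\aleph_n$, but is neither stable in $\aleph_n$ nor categorical above it.

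For general classes with amalgamation, Shelah \cite{sh394} transfers categoricity downward from a large successor. Assuming the weak generalized continuum hypothesis ($2^\nu<2^{\nu^+}$ for all $\nu$), Shelah and Vasey \cite{shva} prove eventual categoricity, and Vasey \cite{vaspec} shows that categoricity in some $\lambda\geq\lsn^{+\omega}$, with arbitrarily large models, implies categoricity from $\min(\lambda,H)$ on. These arguments use a weak diamond at each of $\omega$ consecutive cardinals to make higher amalgams unique. Most recently, eventual categoricity has been proved in ZFC for all AECs \cite{oaiev}. The threshold there cannot in general be $H$, since under the continuum hypothesis the conjecture with that threshold is false \cite{oaich}.

We show that with amalgamation the conjecture is a theorem of ZFC, and indeed that Vasey's transfer from $\lsn^{+\omega}$ needs no cardinal arithmetic (Theorem~\ref{catthm}). Nearly all of the work goes into the first half of Morley's argument. Theorem~\ref{stabthm} says that a class with a monster model whose Ehrenfeucht--Mostowski models are saturated in one cardinal $\lambda\geq\lsn^{+\omega}$ is stable in every cardinal and weakly $\lsn$-tame. By the Hart--Shelah examples, $\lsn^{+\omega}$ cannot be replaced by any $\lsn^{+n}$ in either theorem. The preprint \cite{oaiev} is used once, in Section~\ref{seccat}, to pass from a proper class of categoricity cardinals to two consecutive ones. Theorem~\ref{stabthm} does not depend on it.

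As in Shelah's theory of excellence \cite{sh87,shbook,shva}, we trade cardinality for dimension and study cubes of models. The difference is that we make no attempt to prove that amalgams are unique below $\lsn^{+\omega}$. There we prove only that an automorphism of \emph{one} face of a cube extends to the cube. This weaker property passes from a class to its class of pairs in ZFC (Sections~\ref{secind} and~\ref{secfin}). At $\lsn^{+\omega}$, a back-and-forth of length $\omega$ turns it into control over all faces at once (Section~\ref{seccubes}), and that is enough to climb through the larger cardinals (Section~\ref{sectransf}). Several ingredients are adapted from earlier work. Proposition~\ref{unique} is akin to the proof of canonicity of forking in \cite{bgkv}. The dominated triples of Section~\ref{secfin} descend from the uniqueness triples and orthogonality calculus of \cite{shbook}. The commutator in Lemma~\ref{gap} comes from the proof of quasiminimal excellence in \cite{bhhkk}.

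\section{\large\textnormal{PRELIMINARIES}}\label{secprelim}

We assume familiarity with AECs and Galois types as presented in \cite{baldwinbk}, and omit the word ``Galois.'' Throughout, $\aec$ is an AEC,
$$\kappa=\lsn\quad\mbox{and}\quad\mu=\kappa^{+\omega},$$
where $\kappa$ is at least the size of the language. Until Theorem~\ref{catthm} we assume that $\aec$ has amalgamation, joint embedding and arbitrarily large models, and hence a monster model $\monst$. We write $a\equiv_M b$ if $a$ and $b$ have the same type over $M$. The class is \emph{weakly $\kappa$-tame} if types over saturated models are determined by their restrictions to submodels of size $\kappa$. The following facts can be found in \cite{baldwinbk}.

\begin{fact}\label{basic}
\begin{enumerate}
\item For $\chi>\kappa$, a model is $\chi$-saturated if and only if it is $\chi$-model-homogeneous. Hence a saturated model of size $\chi$ is unique, and universal for models of size $\chi$, over any smaller strong submodel.
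\item An increasing $\omega$-sequence of types over a chain of models is realized in $\monst$.
\item There is an Ehrenfeucht--Mostowski blueprint $\Phi$, in a language of size $\kappa$, such that $\EM(I,\Phi)\ksst\EM(J,\Phi)$ for all linear orders $I\subseteq J$.
\item If $M\ksst N$, $|M|=\nu\geq\kappa$ and $|N|\geq\beth_{(2^\nu)^+}$, there is a blueprint for $\aec$ with $\kappa$ function symbols and with constants for $M$, in which every subset closed under the functions is a strong submodel and the hull of each finite set of generators embeds strongly in $N$ over $M$.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{vasat}]\label{vasey}
If an AEC with amalgamation and no maximal models is categorical in $\lambda>\kappa$, then its model of size $\lambda$ is saturated.
\end{fact}

So categoricity in some $\lambda\geq\mu$ implies the following hypothesis, which remains in force until Theorem~\ref{catthm}.

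\begin{hyp}\label{hypo}
There are $\lambda\geq\mu$ and $\Phi$ as in Fact~\ref{basic}(3) such that $\EM(I,\Phi)$ is $\mu$-saturated whenever $|I|=\lambda$.
\end{hyp}

We will apply the same arguments to models, to pairs of models, to pairs of pairs, and so on. It is therefore convenient to set the AEC aside and keep only a functor on linear orders.

For $\kappa\leq\nu\leq\mu$, let $D_\nu$ be the set of finitely supported functions $\nu+1\to\mathbb Q$, ordered by last difference. It has size $\nu$ and contains a copy of $\nu$. It is a sum of $\mathbb Q$ copies of a single order, so $D_\nu\cong D_\nu+D_\nu$. For $\nu\leq\nu'$, the order $D_{\nu'}$ is a sum of copies of $D_\nu$. For $\nu>\mu$ put $D_\nu=D_\mu$.

\begin{defn}
An order $I$ of size at least $\kappa$ is \emph{admissible} if it is a sum of copies of $D_{|I|}$. For admissible $I\subseteq J$, write $I\lhd J$ if $|J\setminus I|=|J|$ and $J$ can be partitioned into intervals isomorphic to $D_{|I|}$, called \emph{blocks}, so that $I$ is a union of blocks.
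\end{defn}

\begin{defn}
By a \emph{functor} we mean a functor $G$ from linear orders to structures in a finitary language, with embeddings as morphisms, that preserves proper inclusions and directed unions and satisfies $|G(I)|\leq|I|+\kappa$.
\begin{enumerate}
\item A structure is \emph{standard} if it is isomorphic to $G(I)$ for an admissible $I$.
\item We write $X\ll Y$ if the inclusion $X\subseteq Y$ is isomorphic to $G(I)\subseteq G(J)$ for some $I\lhd J$. If also $|X|=|Y|$, we call it a \emph{step}.
\item A \emph{tower} is a continuous chain with $X_i\ll X_{i+1}$ for all $i$.
\item $W$ is \emph{full over} a set $A$ if $A\subseteq V\ll W$ for some step $V\ll W$.
\end{enumerate}
\end{defn}

A \emph{window} is an elementary submodel $\wa$ of a large $H(\vartheta)$ that contains the objects under discussion and satisfies $\kappa\leq|\wa|\subseteq\wa$.

\begin{lemma}\label{reflect}
Let $\wa$ be a window.
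\begin{enumerate}
\item If $X\ll Y$, then $X\cap\wa\ll Y\cap\wa$. If $Y$ is standard and $|\wa|<|Y|$, then $Y\cap\wa\ll Y$.
\item If $X\ll Y$ is a step, $\wa'$ is a window with $\wa\in\wa'$, and $|\wa|=|\wa'|<|Y|$, then $Y\cap\wa'$ is full over $(Y\cap\wa)\cup(X\cap\wa')$.
\end{enumerate}
\end{lemma}
\pf Take a representation $G(I)\subseteq G(J)$ in $\wa$. Then $G(J)\cap\wa=G(J\cap\wa)$, and $J\cap\wa$ is a union of pieces of any partition of $J$ in $\wa$ whose pieces have size at most $|\wa|$. This gives (1). For (2), use $V=G((J\cap\wa)\cup(I\cap\wa'))$.\epf

A \emph{resolution} of a standard $Y$ of size $\chi>\kappa$ is a sequence $(Y\cap\wa_i)_{i<\chi}$, where the $\wa_i$ form a continuous chain of windows with $i\subseteq\wa_i\in\wa_{i+1}$ and $|\wa_i|=|\wa_0|+|i|<\chi$. It is a tower of steps with union $Y$. The property that we wish to propagate is uniqueness of steps:
\begin{description}
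\item[(U$_\nu$)] If $X\ll Y$ and $X'\ll Y'$ are steps of size $\nu$, every isomorphism $X\to X'$ extends to an isomorphism $Y\to Y'$.
\end{description}
For standard $X\subseteq Y$, write $X\leq Y$ if $X\ll W$ for some step $Y\ll W$.

\begin{lemma}\label{towers}
Let $\chi>\kappa$, and assume {\rm(U$_\nu$)} for $\kappa\leq\nu<\chi$. For structures of size at most $\chi$:
\begin{enumerate}
\item Standard structures of the same size are isomorphic. If $X\ll Y$, $X'\ll Y'$, $|X|<\chi$ and $|Y|=|Y'|$, every isomorphism $X\to X'$ extends to an isomorphism $Y\to Y'$.
\item If $|Y|<\chi$ and $X\ll Y\ll Z$, then $X\ll Z$.
\item The union $Y$ of a tower of limit length with members of size less than $\chi$ is standard, and $X\ll Y$ for each member $X$.
\item If $|Y|<\chi$ and $X\subseteq Y\ll W$, then $X\leq Y$ if and only if $X\ll W$. If $X\leq Y$ and $|X|<|Y|<\chi$, then $X\ll Y$.
\end{enumerate}
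\end{lemma}
\pf Every admissible $I$ of size $\kappa$ has some $I_0\lhd I$ with $I_0\cong D_\kappa$, so (U$_\kappa$) gives uniqueness in size $\kappa$. The rest of (1) follows by extending isomorphisms along resolutions.

Thus the isomorphism type of a tower depends only on the sizes of its members, and for (2) and (3) one example with the given sizes suffices. For (2) this is clear. For (3), use induction on the length and pass to a cofinal subtower of regular length $\sigma$ whose sizes are constant or strictly increasing. If they equal $\nu\geq\sigma$, take $G(I_i)$, where $I_i$ is the sum of $1+i$ copies of an admissible order of size $\nu$. Otherwise take the traces of a continuous chain of windows on a standard structure of size $|Y|$.

In (4), $X\leq Y$ implies $X\ll W$ by (1) and (2), and the converse follows by applying Lemma~\ref{reflect} with $|\wa|=|Y|$. For the last assertion take $|\wa|=|X|$, so that $X\leq Y\cap\wa\ll Y$.\epf

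We use these two lemmas constantly, often without comment. Note that they let us refine any step into a tower of length $\omega+1$.

\begin{defn}
A functor is \emph{tidy} if it satisfies (U$_\nu$) for $\kappa\leq\nu<\mu$, and also:
\begin{description}
\item[(C)] If $|W|<\mu$ and $X$ is the union of a tower whose members are all $\ll W$, then $X\leq W$.
\end{description}
\end{defn}

Let $G_0(I)=\EM(I^{<\omega},\Phi)$, with $I^{<\omega}$ ordered lexicographically. This use of $I^{<\omega}$ is standard; see \cite{sh394,baldwinbk}.

\begin{prop}\label{base}
The functor $G_0$ is tidy. On standard structures of size less than $\mu$, the relation $\leq$ agrees with $\ksst$, and steps are universal extensions.
\end{prop}
\pf Let $I$ have size $\nu\in[\kappa,\mu)$ and contain a copy of $\nu$, and add a point $b$ to $I$. The sequences beginning with $b$ lie in a single cut of $I^{<\omega}$ and include a copy of $\nu^{<\omega}$, hence of every ordinal below $\nu^+$. Inserting a copy of $\lambda$ into this cut gives a $\nu^+$-saturated model. Any extension of $G_0(I)$ of size $\nu$ embeds into that model over $G_0(I)$, using only $\nu$ of the new generators. So $G_0(I\cup\{b\})$ is universal over $G_0(I)$.

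If $I\lhd J$ both have size $\nu$, remove $\omega$ points of $J\setminus I$ and put them back one at a time. This exhibits $G_0(J)$ as the union of an $\omega$-chain of universal extensions of $G_0(I)$, and so of any $X\ksst G_0(I)$ of size $\nu$. Such unions are unique over the base, by back-and-forth. Hence (U$_\nu$) holds, and $X\ksst Y$ implies $X\leq Y$ for standard structures of size $\nu$. Lemma~\ref{reflect} extends this to unequal sizes. The converse follows from coherence, and (C) from the axiom on unions of chains.\epf

\section{\large\textnormal{INDEPENDENCE}}\label{secind}

In this section and the next, fix a tidy functor $G$, a cardinal $\nu\in[\kappa,\mu)$, and a standard structure $\amb$ of size $\nu^{++}$. A \emph{model} is an $X\ll\amb$ of size $\nu$, and a \emph{large model} is an $X\ll\amb$ of size $\nu^+$. The letters $A,B,C$ denote subsets of $\amb$ of size at most $\nu$, and we write $AB$ for $A\cup B$. To \emph{move} something \emph{over $A$} is to apply an automorphism of $\amb$ that fixes $A$ pointwise.

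By Section~\ref{secprelim}, every such set lies in a model, $X\subseteq Y$ implies $X\leq Y$, and isomorphisms between models or between large models extend to automorphisms of $\amb$. If $X\ll Y$, any set of size at most $|Y|$ can be moved into $Y$ over $X$. By (C), the union of a tower of models is a model or a large model.

\begin{defn}
A triple of models $(X,Y,Z)$ with $X\ll Y$ and $X\ll Z$ is \emph{generic} if there is a large model $Z^+\supseteq Z$, the \emph{witness}, with the following property: every isomorphism over $X$ from $Z$ onto a model $Z'\subseteq Z^+$ extends to an automorphism of $\amb$ that maps $Y$ onto $Y$.
\end{defn}

In this case $(X,Y,Z')$ is generic whenever $X\ll Z'\subseteq Z^+$. The automorphism is not required to fix $Y$ pointwise, and this is why the next lemma needs no weak diamond.

\begin{lemma}\label{club}
Let $X^+\ll Y^+$ be large models, with resolutions $(X_i)$ and $(Y_i)$ given by the same windows of size $\nu$. For club many $i<\nu^+$, the triple $(X_i,Y_i,X_{i+1})$ is generic with witness $X^+$.
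\end{lemma}
\pf Say that a map \emph{lifts at $i$} if it extends to an automorphism of $\amb$ preserving $Y_i$. Call $i$ bad if some isomorphism $e$ over $X_i$, from $X_{i+1}$ onto a model in $X^+$, does not lift at $i$. If $i$ is bad, every automorphism of $X_i$ extends to an isomorphism of $X_{i+1}$ onto a model in $X^+$ that does not lift at $i$. Indeed, extend it to an automorphism $f$ of $X_{i+1}$; then $f$ and $ef$ cannot both lift.

Build an automorphism $h$ of $X^+$ as the union of automorphisms of the $X_i$, for $i$ in a club. At stage $i$, extend the given map to $X_{i+1}$, in a way that does not lift if $i$ is bad. Then choose $j$ such that $X_{i+1}$ and its image are both $\ll X_j$, and use (U$_\nu$) to extend to an automorphism of $X_j$.

By (U$_{\nu^+}$), the map $h$ extends to an automorphism of $\amb$ that preserves $Y^+$, and therefore preserves $Y_i$ for club many $i$. No stage of the construction that lies in this club is bad.\epf

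\begin{prop}\label{unique}
If $(X,Y,Z)$ is generic, so is $(X,Z,Y)$. If $(X',Y',Z')$ is also generic, every isomorphism $Z\to Z'$ that maps $X$ onto $X'$ extends to an automorphism of $\amb$ that maps $Y$ onto $Y'$.
\end{prop}
\pf Let $\Theta$ be the sum of $\nu^++\nu^+$ copies of $D_{\nu^+}$, each divided in the same way into blocks of type $D_\nu$. Apply Lemma~\ref{club} to a copy of $G(\Theta)\ll G(\Theta+D_{\nu^+})$ in $\amb$. We get unions of blocks $I\lhd\Theta$ and $P\lhd D_{\nu^+}$, of size $\nu$, such that the triples
$$(G(I),\,G(I+P),\,V),\qquad G(I)\ll V\subseteq G(\Theta),$$
are generic and conjugate to one another over $G(I)$. Let $t$ be their conjugacy class over $G(I)$.

We claim that $(X,Z,Y)\in t$ for every generic $(X,Y,Z)$ with $X=G(I)$. Let $Z^+$ be a witness, and choose a large model $W\gg Z^+$ containing $Y$. Let $\Theta^*$ be $\Theta$ with one more copy of $D_{\nu^+}$ inserted between its two halves. We may identify $Z^+\ll W$ with $G(\Theta)\ll G(\Theta^*)$ over $X$. Then $Y\subseteq G(R)$ for some union of blocks $R\supseteq I$ of size $\nu$. Choose a copy $P'$ of $P$ in one of the copies of $D_{\nu^+}$ in $\Theta$ above $R$, and put $Z'=G(I+P')$. By genericity, $(X,Y,Z)$ is conjugate to $(X,Y,Z')$ over $X$.

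Now send the middle part of $R$ to a copy of $D_{\nu^+}$ far out in the first half of $\Theta$, and send $P'$ to $P$. This maps $R+P'$, over $I$, onto a union of blocks of $\Theta+D_{\nu^+}$. The induced isomorphism of models takes $(X,Z',Y)$ to a triple in the displayed family, which proves the claim.

Every model is conjugate to $G(I)$. So genericity is symmetric, and any two generic triples with the same first term $X$ are conjugate over $X$. Finally, by the definition of genericity, we may correct the conjugating map by any automorphism of $Z$ over $X$.\epf

Thus a generic triple stays generic when $Y$ or $Z$ is replaced by a smaller model that is still $\gg X$. Thinning the resolutions in Lemma~\ref{club}, we fix \emph{reference towers} $(X_i)$ and $(Y_i)$ of length $\nu^+$ such that, for all $i<j$, the triple $(X_i,Y_i,X_j)$ is generic, $Y_i\cap X_j=X_i$, and $Y_j$ is full over $Y_iX_j$.

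\begin{defn}
For a model $X$, write $A\perp_X B$ if there is a generic triple $(X,Y,Z)$ with $A\subseteq Y$ and $B\subseteq Z$.
\end{defn}

This relation is invariant, symmetric and monotone, and it implies $A\cap B\subseteq X$. If $X\ll Y$ and $X\ll Z$, then $Y\perp_X Z$ says exactly that $(X,Y,Z)$ is generic.

\begin{prop}\label{calculus}
\begin{enumerate}
\item[(a)] (Conjugacy) There is a model $Z\gg X$ with $A\perp_X Z$, and any one such model can be moved onto any other over $XA$.
\item[(b)] (Extension) If $A\perp_X B$, then for any $C$ we can move $B$ over $XA$ so that $AC\perp_X B$.
\item[(c)] (Base monotonicity) If $X\ll Z$ and $A\perp_X ZB$, then $A\perp_Z B$.
\item[(d)] (Transitivity) If $X\subseteq Z$, $A\perp_X Z$ and $A\perp_Z B$, then $A\perp_X ZB$.
\item[(e)] (Exchange) If $A\perp_X B$ and $AB\perp_X C$, then $A\perp_X BC$.
\item[(f)] (Local character) Let $(Z_i)_{i\leq\delta}$ be a tower of models, with $\delta$ a limit. If $A\perp_{Z_0}Z_\delta$ and $c$ is finite, then $Ac\perp_{Z_i}Z_\delta$ for all large $i<\delta$.
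\item[(g)] If $(M_i)$ and $(P_i)$ are towers of models of length $\nu^+$ with $M_i\subseteq P_i$, then for club many $i$ we have $P_i\perp_{M_i}M_j$ for all $j$.
\item[(h)] If $Z^+$ is a large model and $X\subseteq Z^+$, the model $Z$ in {\rm(a)} can be found inside $Z^+$.
\item[(i)] If an automorphism $g$ of $\amb$ fixes the finite tuple $a$, and $X\ll gX$, then $a\perp_X gX$.
\end{enumerate}
\end{prop}
\pf (a) Existence holds because all steps are conjugate. Let $(X,Y,Z)$ and $(X,Y',Z')$ be generic with $A\subseteq Y\cap Y'$, and take $Z''\gg X$ with $YY'\perp_X Z''$. By Proposition~\ref{unique} we can move $Z$ onto $Z''$ over $Y$, and $Z''$ onto $Z'$ over $Y'$. Part (b) follows.

(c) Take a generic $(X,Y,Z')$ with $A\subseteq Y$, $B\subseteq Z'$ and $Z\ll Z'$. By Proposition~\ref{unique}, we may assume that $(X,Y,Z,Z')=(X_0,Y_0,X_1,X_2)$. Then $A\subseteq Y_1$ and $Y_1\perp_{X_1}X_2$.

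(d) By (a), it is enough to find one $Z'\gg Z$ with $A\perp_Z Z'$ and $A\perp_X Z'$. If $X\ll Z$, we may assume that $X=X_0$, $A\subseteq Y_0$ and $Z=X_1$, and we take $Z'=X_2$. In general we may assume instead that $Z\ll X_1$. Choose $Z'\gg Z$ with $Z'\perp_Z X_1$, and move it into $X_2$ over $X_1$. Then $A\perp_X Z'$. Also $Z'\perp_{X_1}A$, so $Z'\perp_Z A$ by the first case.

(e) Choose $Y\gg X$ containing $B$ with $A\perp_X Y$. By (b) we may assume that $AY\perp_X C$. Then $A\perp_Y C$ by (c), and $A\perp_X YC$ by (d).

(f) We may assume that $Z_i=X_i$ for $i\leq\delta$ and that $A\subseteq Y_0$. Move $c$ into $Y_\delta$ over $Y_0X_\delta$. Then $Ac\subseteq Y_i$ for all large $i<\delta$.

(g) The unions $M^+\subseteq P^+$ are large models. Take a large model $N^+\gg P^+$ and apply Lemma~\ref{club} to $M^+\ll N^+$.

(h) By (g) there is a model $X'$ with $X\ll X'\subseteq Z^+$ such that $A\perp_{X'}B$ for all $B\subseteq Z^+$. Choose $Z\gg X$ with $Z\perp_X X'$, move it into $Z^+$ over $X'$, and apply (d).

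(i) Otherwise the tower $(g^nX)_{n<\omega}$ contradicts (f).\epf

We refer to the following consequence of (c), (d) and (f) as \emph{continuity}. If $(Z_i)_{i\leq\delta}$ is a tower, $X\ll Z_0$, $A\perp_X Z_\delta$, $c$ is finite, and $Ac\perp_X Z_i$ for all $i<\delta$, then $Ac\perp_X Z_\delta$.

\section{\large\textnormal{FINITE CHARACTER AND PAIRS}}\label{secfin}

Our next goal is to show that independence of models can be checked on finite tuples. Say that $B$ is \emph{free from $Z$ over $M$} if $b\perp_M Z$ for every finite $b\subseteq B$.

\begin{defn}
A \emph{marked triple} $(M,P,B)$ consists of models $M\subseteq P$ and a set $B\subseteq P$.
\begin{enumerate}
\item $(M',P',B')$ \emph{extends} $(M,P,B)$ if $M\ll M'$, $P\ll P'$, $B\subseteq B'$, and $B$ is free from $M'$ over $M$.
\item $(M,P,B)$ is \emph{dominated} if $P\perp_M Z$ for every model $Z\supseteq M$ from which $B$ is free over $M$.
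\end{enumerate}
\end{defn}

Extension is transitive. By continuity, the union of a continuous chain of extensions of length less than $\nu^+$ extends each member.

\begin{lemma}\label{density}
\begin{enumerate}
\item Every marked triple has a dominated extension with the same marked set.
\item For every model $Z$ and finite $d$ there is a model $Z[d]\supseteq Zd$ such that $A\perp_Z d$ implies $A\perp_Z Z[d]$.
\item Let $(M,P,B)$ be dominated, let $d$ be finite with $d\perp_M P$, and let $Z\gg M$. If $Bd$ is free from $Z$ over $M$, then $Pd\perp_M Z$.
\end{enumerate}
\end{lemma}
\pf (1) If $Z$ shows that $(M,P,B)$ is not dominated, take $M'\gg Z$ with $P\perp_Z M'$. This gives an extension $(M',P',B)$ with $P\not\perp_M M'$. By Proposition~\ref{calculus}(g), we cannot repeat this $\nu^+$ times.

(2) By (1) there is a dominated $(Z',P',d)$ with $Z\ll Z'$ and $d\perp_Z Z'$. By local character, $d\perp_{Z_0}Z$ for some $Z_0\ll Z$. Then $d\perp_{Z_0}Z'$, so we can move $Z'$ onto $Z$ over $d$. Let $Z[d]$ be the image of $P'$.

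(3) Let $b\subseteq B$ be finite. Exchange gives $b\perp_M Zd$. Hence $b\perp_Z d$, so $b\perp_Z Z[d]$, so $b\perp_M Z[d]$. By domination, $P\perp_M Zd$. Since $Z\perp_M d$, exchange gives $Z\perp_M Pd$.\epf

\begin{lemma}\label{key}
If $(M,P,B)$ is dominated and $c\notin P$, there is a dominated extension $(M',P',B')$ with $Pc\perp_M M'$ and $c\not\perp_P P'$.
\end{lemma}
\pf By Lemma~\ref{density}(1) there is a dominated extension $(Z,P_1,B)$ with $c\in P_1$. If $Pc\perp_M Z$ we are done, so suppose not. We do have $P\perp_M Z$. Hence there is a large model $Z^+\supseteq Z$ such that $P\perp_M C$ for all $C\subseteq Z^+$.

Enumerate $Z$ as $\{z_i:i<\nu\}$. We try to build a tower $(Z_i)_{i\leq\nu}$ in $Z^+$ with $M\ll Z_0$, $z_i\in Z_{i+1}$ and $Pc\perp_M Z_i$. Proposition~\ref{calculus}(h) gives $Z_0$, and continuity handles limits. Given $Z_i$, choose $Z_i[z_i]$ inside $Z^+$. If $Pc\perp_M Z_i[z_i]$, then (h) and transitivity give a suitable $Z_{i+1}\gg Z_i[z_i]$. The construction cannot be completed, as $Pc\not\perp_M Z$. So there are a model $N\gg M$ and an element $d$ with
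$$Pc\perp_M N,\qquad P\perp_M N[d],\qquad Pc\not\perp_M N[d].$$

Moving $Z$ onto $N$ over $P$, we get a dominated extension $(N,W,B)$ of $(M,P,B)$. The set $B$ is free from $N[d]$ over $N$, so $d\perp_N W$. If $d\perp_W c$, then $d\perp_N Wc$, so $Pc\perp_N N[d]$, so $Pc\perp_M N[d]$, which is false. Hence $c\not\perp_W d$.

Take a model $W'\supseteq Wd$ and a dominated extension $(M',P',Bd)$ of $(N,W',Bd)$. By Lemma~\ref{density}(3), $Wd\perp_N M'$. After moving $M'$ and $P'$ over $Wd$, we have $Wdc\perp_N M'$, and so $Pc\perp_M M'$. Finally, $c\perp_P P'$ would give $c\perp_W d$ by base monotonicity.\epf

\begin{thm}[Finite character]\label{finchar}
If $X\ll Y$ and $X\subseteq Z$ are models and $Y$ is free from $Z$ over $X$, then $Y\perp_X Z$.
\end{thm}
\pf All steps are conjugate, so it suffices to find one dominated triple $(M,P,B)$ with $M\ll P$.

First build a continuous chain of extensions $T_i=(M_i,P_i,B_i)$, for $i<\nu^+$. If $T_i$ is not dominated, arrange that $P_i\not\perp_{M_i}M_{i+1}$. If it is dominated, choose $N\gg M_i$ with $P_i\perp_{M_i}N$ and a model $W$ full over $P_iN$, and let $T_{i+1}$ extend $(N,W,W)$. By Proposition~\ref{calculus}(g), $T_i$ is dominated for all $i$ in a club $\Gamma$.

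If $i\in\Gamma$ and $(M',P',B')$ extends $T_i$, we can move $M'$ onto $N$ over $P_i$, and then $P'$ into $W$ over $P_iN$. Reversing these moves, we see:
\begin{quote}
$(*)$ If $i\in\Gamma$ and $j>i$, then $T_j$ can be moved over $P_i$ so as to extend any given extension of $T_i$.
\end{quote}

We now embed a subchain in the reference towers. We construct a continuous increasing sequence $i(\alpha)\in\Gamma$ and increasing isomorphisms $f_\alpha$ of $P_{i(\alpha)}$ onto models $Q_\alpha\subseteq Y_\alpha$, with $f_\alpha(M_{i(\alpha)})=X_\alpha$. The first and limit stages are clear. At stage $\alpha+1$ we attend to a given $c\in Y_\alpha\setminus Q_\alpha$; if there is none, we are finished.

Identify $T_{i(\alpha)}$ with its image, and let $(M',P',B')$ be given by Lemma~\ref{key}. Let $i(\alpha+1)$ be the next point of $\Gamma$. By $(*)$, some copy $(M'',P'',B'')$ of $T_{i(\alpha+1)}$ over $Q_\alpha$ extends $(M',P',B')$. By domination $P'\perp_{M'}M''$, and after a move over $P'$ we have $P'c\perp_{M'}M''$. Therefore $Q_\alpha c\perp_{X_\alpha}M''$. So we can move $M''$ onto $X_{\alpha+1}$ over $Q_\alpha c$, and then $P''$ into $Y_{\alpha+1}$ over $Y_\alpha X_{\alpha+1}$. This defines $f_{\alpha+1}$, and
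$$c\not\perp_{Q_\alpha}Q_{\alpha+1}.$$

With suitable bookkeeping there is a limit $\delta<\nu^+$ such that every element of $Y_\delta\setminus Q_\delta$ has been attended to cofinally often below $\delta$. By local character there is no such element. So $T_{i(\delta)}$ is a dominated triple whose pair of models is isomorphic to $X_\delta\ll Y_\delta$.\epf

\begin{cor}\label{frames}
Let $I\lhd J$ and $P$ be admissible of size $\nu$, and regard $G(J+P)$ as a model. Then $G(I+P)\perp_{G(I)}G(J)$.
\end{cor}
\pf Let $a$ be a finite tuple in $G(s+P)$, where $s\subseteq I$ is finite, and let $I_0\subseteq I$ be a nonempty finite union of blocks containing $s$. We show that $a\perp_{G(I_0)}G(J_0)$ for every union of blocks $J_0$ with $I_0\subsetneq J_0\subseteq J$.

Suppose that $J_0$ has finitely many blocks. Each block is a sum of $\mathbb Q$ copies of one order, so there is an isomorphism $I_0\to J_0$ that fixes $s$. Extend it by the identity on $P$ and apply Proposition~\ref{calculus}(i). The general case follows by continuity and induction on the number of blocks.

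Hence $a\perp_{G(I)}G(J)$ by base monotonicity, and Theorem~\ref{finchar} applies.\epf

We can now pass to pairs. Let $G'(I)$ be $G(I+I)$ with a new predicate naming the image of $G(I)$ under the inclusion of the left summand. We write such structures as $(X,Y)$, where $X\subseteq Y$ is the predicate. By (U$_\nu$), the standard structures of size $\nu$ for $G'$ are exactly the steps of size $\nu$ for $G$.

\begin{thm}\label{pairs}
If $G$ is tidy, so is $G'$. Moreover:
\begin{enumerate}
\item For models $X,Y,Z,W$, we have $(X,Y)\ll(Z,W)$ if and only if $(X,Y,Z)$ is generic and $W$ is full over $YZ$. In particular, this implies $(X,Z)\ll(Y,W)$.
\item If $I\lhd I^*$, $J\lhd J^*$, $|I|=|J|<\mu$ and $|I^*|=|J^*|\leq\mu$, then
$$(G(I),G(I+J))\ll(G(I^*),G(I^*+J^*)).$$
\end{enumerate}
\end{thm}
\pf Any two models that are full over the same set are isomorphic over it, since each is isomorphic over that set to a common $\ll$-extension. So, by Proposition~\ref{unique}, if two quadruples satisfy the condition in (1), every isomorphism between their pairs $(X,Y)$ extends to an isomorphism between their pairs $(Z,W)$.

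When all four orders in (2) have size $\nu$, the condition in (1) holds, by Corollary~\ref{frames} and the step $G(I^*+J)\ll G(I^*+J^*)$. This proves (U$_\nu$) for $G'$, part (1), and part (2) for equal sizes. As $\nu<\mu$ was arbitrary, the rest of (2) follows by resolving $I^*$ and $J^*$ and applying Lemma~\ref{towers} to $G'$.

For (C), let $(X,Y)$ be the union of a tower of pairs of limit length whose members are $\ll(Z_0,W_0)$. By Lemma~\ref{reflect} we may assume that $|W_0|=|Y|=\nu$. Take a step $(Z_0,W_0)\ll(Z,W)$, and regard $W$ as a model. By (C) for $G$, the structures $X$ and $Y$ are models, $X\ll Z$, and $W$ is full over $YZ$.

A finite tuple $a$ from $Y$ lies in some member of the tower. That member is $\ll(X,Y)$ and $\ll(Z,W)$, so these two pairs are isomorphic over $a$. Hence $a\perp_X Z$, by Proposition~\ref{calculus}(i). By finite character and (1), $(X,Y)\ll(Z,W)$, as required.\epf

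\section{\large\textnormal{CUBES OF SIZE $\kappa^{+\omega}$}}\label{seccubes}

Put $G_{n+1}=G_n'$. All of these functors are tidy. We call a standard structure $S$ for $G_n$ a \emph{cube}. It is a model in $\aec$ with $n$ predicates $\partial_jS$, one for each \emph{direction} $j$. We regard the \emph{face} $\partial_jS$ as carrying the remaining predicates, and write $S^j$ for $S$ with the $j$th predicate forgotten.

\begin{lemma}\label{symm}
Permuting the directions of a cube of size less than $\mu$ gives a cube.
\end{lemma}
\pf Use induction on $n$. For the transposition of the last two directions, apply Theorem~\ref{pairs}(1). For a permutation of the first $n-1$ directions, take a cube $X$ with $n-1$ directions and size $\nu^+$, and windows $\wa\in\wa'$ of size $\nu$. Then $X\cap\wa\ll X\cap\wa'$ is the cube with $n$ directions and size $\nu$. The same is true after the permutation, since $X$ remains a cube.\epf

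So for every direction $j$, a structure $S$ of size less than $\mu$ is a cube if and only if $\partial_jS\ll S^j$ is a step. If $E$ is a set of directions, an automorphism of $S$ is \emph{$E$-trivial} if it fixes $\partial_eS$ pointwise for each $e\in E$. We would like to extend $E$-trivial automorphisms along $\ll$. Below $\mu$ we can do this when the automorphism is already defined in some extra directions.

\begin{lemma}\label{gap}
Let $S$ be a cube of size $\nu<\mu$, let $E$ be a set of $m$ directions, and let $X=\partial_{d_1}\cdots\partial_{d_m}S$, where $d_1,\dots,d_m$ are distinct directions outside $E$. Let $h$ be an $E$-trivial automorphism of $S$. If $X\ll X^*$ and $|X^*|\leq\mu$, then $h\restr X$ extends to an $E$-trivial automorphism of $X^*$.
\end{lemma}
\pf By Lemmas~\ref{reflect} and~\ref{towers}, it is enough to treat a single $X^*$ of size $\mu$, and the case $m=0$ is known. Proceed by induction. Let $e\in E$, which we may take to be the last direction of $X$, and put $d=d_m$ and $T=\partial_{d_1}\cdots\partial_{d_{m-1}}S$. Let $G$ be the functor for the directions of $X$ other than $e$.

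Let $I^*=D_\mu$, and let $I$ be one of its blocks of type $D_\nu$. Let $J^*$ be the sum of $\mathbb Z$ copies of $I^*$, and let $J_k$ be the copy of $I$ in the $k$th summand. By Theorem~\ref{pairs} and Corollary~\ref{frames}, we may identify
$$T=G(I+J_0+J_1+J_2),\quad\partial_dT=G(I+J_0),\quad\partial_eT=G(I+J_1).$$
Thus $X=(G(I),G(I+J_0))$. Put
$$T'=(G(I),G(I+J_0+J_1+J_2)),\qquad X^*=(G(I^*),G(I^*+J^*)).$$
By Theorem~\ref{pairs}(2), $X\ll X^*$ and $T'\ll X^*$.

Let $S'$ be $S$ with the direction $d$ forgotten and $\partial_eS$ replaced by $\partial_e\partial_dS$. It is a cube, because $\ll$ is transitive, and $\partial_{d_1}\cdots\partial_{d_{m-1}}S'=T'$. By the induction hypothesis, $h\restr T'$ extends to an $(E\setminus\{e\})$-trivial automorphism $g$ of $X^*$. The shift of $J^*$ induces an $\{e\}$-trivial automorphism $\pi$ of $X^*$ that maps $X$ into $\partial_eT$.

The commutator $g\pi^{-1}g^{-1}\pi$ is $E$-trivial, since on each face named in $E$ one of $g$ and $\pi$ is the identity. For $x\in X$, the point $\pi x$ is fixed by $g$, so the commutator sends $x$ to $gx=hx$.\epf

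Extra directions can be had at the cost of finitely many cardinals. Let $S$ be a cube of size between $\nu^{+r}$ and $\mu$, where $r\geq1$, and let $g$ be a partial injection on $S$. Two windows $\wa\in\wa'$ of size $\nu^{+(r-1)}$ give a step $S\cap\wa\ll S\cap\wa'$, which is a cube with one more direction. After $r$ such reductions we reach a cube $\tilde S\subseteq S$ of size $\nu$ with $r$ new directions. Both $\tilde S$ and its new faces are closed under $g$ and $g^{-1}$. The intersection of the new faces, which we call the \emph{bottom}, is $\ll S$ and can be made to contain any given set of size $\nu$. We call $\tilde S$ an \emph{$r$-fold reduction} of $(S,g)$.

\begin{thm}\label{atmu}
Let $S$ be a cube of size $\mu$, let $j$ be a direction, and let $E$ be a set of other directions. Every $E$-trivial automorphism of $\partial_jS$ extends to an $E$-trivial automorphism of $S$.
\end{thm}
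\pf Put $X=\partial_jS$, $m=|E|$ and $r=2m+2$. Let $\mathcal G$ and $\mathcal H$ be the groups of $E$-trivial automorphisms of $S$ and of $X$. In this proof, \emph{small} means of size less than $\mu$.

\medskip\noindent\emph{Step 1: If $h\in\mathcal H$ and $B\subseteq X$ is small, some $g\in\mathcal G$ agrees with $h$ on $B$.}

Take a $(2m+1)$-fold reduction $\tilde S$ of $(S,h)$ with $B$ in its bottom. Let $S_1$ be the intersection of $m+1$ of its new faces. By Lemma~\ref{gap}, applied within $\partial_j\tilde S$, the map $h\restr\partial_jS_1$ extends along $\partial_jS_1\ll S_1^j$ to an $E$-trivial automorphism of $S_1$. There remain $m$ new directions. So, by Lemma~\ref{gap} again, the restriction of this automorphism to the bottom extends to a member of $\mathcal G$.

\medskip\noindent\emph{Step 2: For each small $C\subseteq S$ there is a small $D(C)\subseteq X$ such that, if $h$ fixes $D(C)$ pointwise, the map $g$ in Step~1 can be chosen to fix $C$ pointwise.}

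Let $\nu=|C|+\kappa$. Choose $D\ll S$ of size $\nu^{+r}$ containing $C$, and put $D(C)=D\cap X$. Given $h$ and $B$, take $g\in\mathcal G$ agreeing with $h$ on $B\cup D(C)$. Choose a $g$-invariant $S_0$ of size $\nu^{+r}$ with $D\ll S_0\ll S$, and regard $(D,S_0)$ as a cube with a new direction $\ell$. Take an $r$-fold reduction $\tilde S$ of this cube and $g$, with $C$ in its bottom. Let $S_1$ be the intersection of $m+1$ of the $r$ new faces.

The map $g$ need not preserve $D$, but it fixes $D\cap X$ pointwise. So it restricts to an $(E\cup\{\ell\})$-trivial automorphism of $\partial_j\tilde S$. By Lemma~\ref{gap}, $g\restr\partial_jS_1$ extends to an $(E\cup\{\ell\})$-trivial automorphism $g_1$ of $S_1$. Then $gg_1^{-1}$ is an $(E\cup\{j\})$-trivial automorphism of $S_1^\ell$ that agrees with $g$ on $C$. There remain $m+1$ new directions, so Lemma~\ref{gap} gives an $(E\cup\{j\})$-trivial automorphism $u$ of $S$ that agrees with $g$ on $C$. Now $u^{-1}g$ fixes $C$ and agrees with $h$ on $B$.

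\medskip\noindent\emph{Step 3: Back-and-forth.}

Fix $h\in\mathcal H$. Call a small partial map $f$ of $S$ \emph{viable} if, for every small $B\subseteq X$, some member of $\mathcal G$ extends both $f$ and $h\restr B$. The empty map is viable, by Step~1.

Let $f$ be viable, and let $C$ be a small set containing its domain. Take $g\in\mathcal G$ extending $f$ and $h\restr D(C)$. Step~2, applied to $g^{-1}h\in\mathcal H$, shows that $g\restr C$ is viable. So we can enlarge the domain of a viable map. We can also enlarge its range, since $f$ is viable for $h$ just when $f^{-1}$ is viable for $h^{-1}$. As $S$ is a union of $\omega$ small sets, there is an $\omega$-chain of viable maps whose union is a bijection of $S$. This union lies in $\mathcal G$ and extends $h$.\epf

\section{\large\textnormal{TRANSFER RESULTS}}\label{sectransf}

We are now in a position to move above $\mu$. Call an inclusion $X\subseteq Y$ of standard structures of size $\chi>\kappa$ \emph{locally strong} if $X_0\ll Y$ for every $X_0\ll X$ of size $\kappa$. In addition to (U$_\chi$), consider the following statements.
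\begin{description}
\item[(S$_\chi$)] Permuting the directions of a cube of size $\chi$ gives a cube.
\item[(L$_\chi$)] If $X\subseteq Y$ is locally strong and $Y\ll W$, all of size $\chi$, then $X\ll W$.
\item[(E$_\chi$)] Theorem~\ref{atmu} holds for cubes of size $\chi$.
\end{description}

From here on, $\perp$ is the relation of Section~\ref{secind} for $\nu=\kappa$. It makes sense inside any standard $W$ of size greater than $\kappa$: pass to $W\cap\wa$ for a window of size $\kappa$, and embed this structure in $\amb$ as a model. The choices do not matter, because isomorphisms between models extend to $\amb$.

\begin{lemma}\label{square}
Assume {\rm(U)} and {\rm(S)} for all the functors $G_n$ in all sizes up to and including $\nu$. Let $(X,Y)\leq(Z,W)$ be standard for $G_{n+1}$ and of size $\nu$. If $X\ll Z$ and $W$ is full over $YZ$, then $(X,Y)\ll(Z,W)$.
\end{lemma}
\pf Take a step $(Z,W)\ll(Z',W')$, and factor the step $(X,Y)\ll(Z',W')$ as $(X,Y)\ll(Z_1,W_1)\ll(Z',W')$. Some automorphism of $Z'$ over $X$ maps $Z_1$ onto $Z$. By (S) and (U) it extends to an automorphism of $W'$ that preserves $Y$. So we may assume that $Z_1=Z$.

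Now $W_1$ is full over $YZ$, since a step $G_{n+1}(I)\ll G_{n+1}(J)$ contains the step $G_n(J+I)\ll G_n(J+J)$. Hence $W$ and $W_1$ are both isomorphic to $W'$ over $YZ$.\epf

\begin{thm}\label{climb}
For all the functors $G_n$, the statements {\rm(U$_\chi$)} and {\rm(S$_\chi$)} hold for $\chi\geq\kappa$, {\rm(L$_\chi$)} holds for $\chi>\kappa$, and {\rm(E$_\chi$)} holds for $\chi\geq\mu$.
\end{thm}
\pf We use induction on $\chi$, for all $n$ at once. Below $\mu$ we know (U) and (S), and (L$_{\kappa^+}$) follows from (C). So let $\chi>\kappa^+$. Lemma~\ref{towers} applies at $\chi$, and steps of size less than $\chi$ are the same thing as cubes with one more direction. Thus (S$_\chi$) follows by permuting the directions in a resolution.

For (L$_\chi$), let $X\subseteq Y\ll W$ be as stated. We prove that $(X,W)$ is standard for $G_{n+1}$, which implies $X\ll W$. Every $Z\ll X$ of size $\kappa$ satisfies $Z\ll W$. For each finite tuple $a$ from $W$, choose $X_a\ll X$ of size $\kappa$ such that $a\perp_{X_a}Z$ for all such $Z$. If there were none, we could build a tower of length $\omega$ contradicting local character.

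Take resolutions $(X_i)$, $(Y_i)$, $(W_i)$ given by the same windows, of size at least $\kappa^+$, which contain the map $a\mapsto X_a$. Each inclusion $X_i\subseteq Y_i$ is locally strong. So $X_i\ll W_i$ by induction, and $P_i=(X_i,W_i)$ is a cube.

We check that $P_i\subseteq P_{i+1}$ is locally strong. Let $Q\ll P_i$ have size $\kappa$, and take a window $\wb$ of size $\kappa$ containing $Q$, $P_i$, $P_{i+1}$ and the map $a\mapsto X_a$. If $a$ is a finite tuple from $W_i\cap\wb$, then $X_a\ll X_i\cap\wb$. Base monotonicity and finite character therefore give
$$(W_i\cap\wb)\perp_{X_i\cap\wb}(X_{i+1}\cap\wb).$$
By Lemma~\ref{reflect}(2), applied to $Y\ll W$, the structure $W_{i+1}$ is full over $W_iX_{i+1}$, and this remains true after intersecting with $\wb$. By Theorem~\ref{pairs}(1),
$$Q\ll P_i\cap\wb\ll P_{i+1}\cap\wb\ll P_{i+1}.$$
So the inclusion is locally strong. By induction $P_i\leq P_{i+1}$, and by Lemma~\ref{square} $P_i\ll P_{i+1}$. Thus $(X,W)$ is the union of a tower, and is standard.

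For (E$_\chi$) we may assume that $\chi>\mu$. Given $S$, $j$, $E$ and an $E$-trivial automorphism $h$ of $\partial_jS$, take a resolution $(S_i)$ of $S$ by windows of size at least $\mu$ that contain $h$. We build increasing $E$-trivial automorphisms $g_i$ of $S_i$ extending $h\restr\partial_jS_i$. The induction hypothesis gives $g_0$, and at limits we take unions.

Regard $S_i\ll S_{i+1}$ as a cube with a new direction $\ell$. By (E) in the direction $\ell$, extend $g_i$ to an $E$-trivial automorphism $g$ of this cube. Then $g^{-1}h$ is an $(E\cup\{\ell\})$-trivial automorphism of its $j$th face. By (E) in the direction $j$, it extends to an $(E\cup\{\ell\})$-trivial automorphism $g'$ of the cube. Put $g_{i+1}=gg'$.

Finally, let $\chi\geq\mu$. The proof of (L$_\chi$), with $X=Y$, shows that every step of size $\chi$ for $G_n$ is standard for $G_{n+1}$. So all such steps are isomorphic, and (E$_\chi$) with $E=\emptyset$ gives (U$_\chi$).\epf

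We return to $\aec$ and $G_0$, and work in $\monst$. From now on all models are strong submodels of $\monst$, and a \emph{$\kappa$-model} is a standard one of size $\kappa$.

\begin{prop}\label{saturated}
Every step is a universal extension, and the standard models of size greater than $\kappa$ are exactly the saturated models.
\end{prop}
\pf Use induction on the size $\chi$, starting from Proposition~\ref{base}. A standard model of size $\chi>\kappa$ is saturated, because each smaller submodel lies in the lower half of a smaller step within it. Now let $X$ be standard and $X\ksst N$, both of size $\chi$. By saturation, $N\ksst Y$ for some standard $Y$ of size $\chi$. The inclusion $X\subseteq Y$ is locally strong, by Proposition~\ref{base}. So by (L$_\chi$), $N$ is contained in a step over $X$, and by (U$_\chi$) it embeds over $X$ in every such step.\epf

Let $M$ be saturated of size greater than $\kappa$, let $X\subseteq M$ be a $\kappa$-model, and let $|A|\leq\kappa$. Write $A\perp_X M$ if $A\perp_X B$ for all $B\subseteq M$ of size $\kappa$.

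\begin{lemma}\label{large}
\begin{enumerate}
\item Given $A$ and $M$, there are $\kappa$-models $X$ with $A\perp_X M$, containing any given subset of $M$ of size $\kappa$.
\item Given $A$, $X$ and $\chi>\kappa$, there is a saturated $M$ of size $\chi$ with $A\perp_X M$, and any one such model can be moved onto any other over $XA$.
\item If $ab\perp_X M$, and $a\equiv_Z b$ for some $\kappa$-model $Z$ with $X\ll Z\subseteq M$, then $a\equiv_M b$.
\end{enumerate}
\end{lemma}
\pf If $(X,Y)\ll(M,N)$ with $|Y|=\kappa$, then $Y\perp_X M$, by Lemma~\ref{reflect} and Theorem~\ref{pairs}. This gives (1) and existence in (2).

For uniqueness in (2), suppose that $A\perp_X M$. Choose pairs $(X_1,Y_1)\ll(X_2,Y_2)\ll(M,N)$, the first two of size $\kappa$, with $X\ll X_1$ and $A\subseteq Y_1$. Take $Y\gg X$ containing $A$ with $Y\perp_X X_2$, and move it over $AX_2$ so that $Y_2$ is full over $YX_2$. Then $(X,Y)\ll(M,N)$.

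Given another such $M'$, with $(X,Y')\ll(M',N')$, take a $\kappa$-model $Y''\gg X$ containing $YY'$, and $(X,Y'')\ll(M'',N'')$ with $|M''|=\chi$. Factoring through a step and using Theorem~\ref{pairs}(1), we see that $(X,Y)$ and $(X,Y')$ are both $\ll(M'',N'')$. So we can move $M$ onto $M''$ over $Y$, and $M''$ onto $M'$ over $Y'$.

(3) Write $c\sim c'$ if $c\equiv_{M'}c'$ for some saturated $M'$ of size $|M|$ with $cc'\perp_X M'$. By (2), ``some'' can be replaced by ``every.'' So $\sim$ is an equivalence relation, invariant under automorphisms that fix $X$ pointwise.

Identify $X$ with $G_0(I)$, take $I\lhd I^*$ with $|I^*|=|M|$, and let $J$ and $J'$ be copies of $D_\kappa$. Embed $G_0(I^*+J+J')$ in $\monst$ over $X$ so that $a\in G_0(I+J)$, and let $a'$ be the corresponding element of $G_0(I+J')$. By Corollary~\ref{frames}, $a'\sim a$, as witnessed by $G_0(I^*)$, and $a\perp_X G_0(I+J')$. After moving $G_0(I+J')$ onto $Z$ over $Xa$, we have $a'\in Z$. An automorphism over $Z$ that takes $a$ to $b$ now shows that $a'\sim b$. Hence $a\sim b$.\epf

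\begin{thm}\label{stabthm}
Let $\aec$ be an AEC with amalgamation, joint embedding and arbitrarily large models. Suppose that $\aec$ is categorical in some $\lambda\geq\lsn^{+\omega}$, or just that it satisfies Hypothesis~\ref{hypo}. Then $\aec$ is stable in every $\chi\geq\lsn$, has a saturated model in every $\chi>\lsn$, and is weakly $\lsn$-tame.
\end{thm}
\pf By Proposition~\ref{saturated}, saturated models exist. Every model of size $\chi$ lies in a standard $X$ of size $\chi$, and a step over $X$ realizes all types over it. Weak tameness follows from parts (1) and (3) of Lemma~\ref{large}.\epf

\section{\large\textnormal{CATEGORICITY}}\label{seccat}

It remains to carry out the second half of Morley's argument. We follow the pattern of \cite{sh394}, \cite{grvacat} and \cite{vadown}, which combine omitting types with the absence of Vaughtian pairs. Since we have only weak tameness, we give the proofs.

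\begin{lemma}\label{omit}
\begin{enumerate}
\item If $\chi>\kappa$ and $N$ is $\chi$-saturated, each subset of $N$ of size $\chi$ lies in a saturated $M\ksst N$ of size $\chi$.
\item Every model of size at least $H=\beth_{(2^\kappa)^+}$ is $\kappa^+$-saturated.
\item $\aec$ is categorical in every cardinal $\theta=\beth_\theta>\kappa$.
\end{enumerate}
\end{lemma}
\pf (1) Using universality of steps and model-homogeneity, build a tower of smaller models in $N$, of length $\chi$, that covers the set. Its union is standard.

For (2) and (3), it suffices by (1) to show the following: if $M\ksst N$, where $M$ has size $\kappa$ or is saturated of larger size, and $|N|\geq\beth_{(2^{|M|})^+}$, then $N$ realizes every type $p$ over $M$. Suppose not, and take the blueprint of Fact~\ref{basic}(4). Each term, applied to an increasing tuple of generators, determines a type over $M$ different from $p$. By weak tameness, it differs from $p$ over a submodel of size $\kappa$. Closing off in $\omega$ steps, we find $M_0\ksst M$ of size $\kappa$ such that no term with constants from $M_0$ realizes $p\restr M_0$.

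The resulting blueprint, with constants only for $M_0$, has a model of size $\lambda$ that is not $\kappa^+$-saturated. For the rest of this section, including the present lemma, we strengthen Hypothesis~\ref{hypo} to categoricity in $\lambda$, so this contradicts Fact~\ref{vasey}.\epf

Here is our one use of eventual categoricity.

\begin{fact}[\cite{oaiev}]\label{eventual}
For each infinite $\kappa$ there is a cardinal $\theta_0$ such that an AEC with L\"owenheim--Skolem number at most $\kappa$ that is categorical in some cardinal $\geq\theta_0$ is categorical in every cardinal $\geq\theta_0$.
\end{fact}

By Lemma~\ref{omit}(3), we may therefore fix $\theta>\kappa$ such that all models of size $\theta$ or $\theta^+$ are saturated.

Call a nonalgebraic type $p$ over a $\kappa$-model $X$ \emph{minimal} if $c\perp_X Z$ whenever $c$ realizes $p$ and lies outside the $\kappa$-model $Z\supseteq X$. Minimal types exist. Otherwise, starting from any $c\notin X_0$, we could build a tower $(X_n)_{n<\omega}$ with $c\notin X_n$ and $c\not\perp_{X_n}X_{n+1}$, contrary to local character. Fix a minimal type $p$ over $X$.

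\begin{lemma}\label{minimal}
Let $M\supseteq X$ be saturated of size greater than $\kappa$.
\begin{enumerate}
\item All realizations of $p$ outside $M$ have the same type over $M$.
\item If $a\notin M$, $X\subseteq X'$ and $a\perp_{X'}M$, there are a $\kappa$-model $X''$ with $X'\ll X''\subseteq M$ and a realization $c$ of $p$ with $c\not\perp_{X''}a$. Any such $c$ lies outside $M$.
\end{enumerate}
\end{lemma}
\pf (1) Let $c$ and $c'$ be two such realizations, and let $Z$ be a $\kappa$-model with $X\ll Z\subseteq M$. By weak tameness it suffices to show that $c\equiv_Z c'$. Choose $X^-\ll X$ with $cc'\perp_{X^-}X$. By minimality and transitivity, there are generic triples $(X^-,Y,Z)$ and $(X^-,Y',Z)$ with $c\in Y$ and $c'\in Y'$. After moving $Y'$ onto $Y$ over $Z$, we have $cc'\perp_{X^-}Z^+$ for a witness $Z^+\supseteq Z$. Since $c\equiv_X c'$, Lemma~\ref{large}(3) applies.

(2) The last assertion holds because $a\perp_{X''}M$. Suppose that the first fails. By conjugacy, $c\perp_{X''}a$ then holds for every realization $c$ of $p$ and every $\kappa$-model $X''\gg X'$ with $a\perp_{X'}X''$. Let $\mathcal F$ be the family of models $N\supseteq X'$ of size $\theta$ with $a\perp_{X'}N$. It is nonempty. It is closed under unions of continuous chains of length at most $\theta$, by continuity: a subset of the union of size $\kappa$ lies in one member of the chain, or in the union of a tower of $\kappa$-models each of which lies in a member.

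We claim that if $N\in\mathcal F$ and $c$ realizes $p$, some member of $\mathcal F$ contains $Nc$. Choose $X''\gg X'$ in $N$ with $ac\perp_{X''}N$. As $c\perp_{X''}a$, there is a $\kappa$-model $Z\gg X''$ containing $c$ with $a\perp_{X''}Z$. Take $N'$ of size $\theta$ with $a\perp_Z N'$. Then $N'\in\mathcal F$. By saturation there is $N''\ksst N'$ of size $\theta$ with $Z\perp_{X''}N''$. By transitivity $Za\perp_{X''}N''$, so we can move $N''$ onto $N$ over $X''ac$. The image of $N'$ proves the claim.

Iterating the claim, we get models $N\ksst N^*$ of size $\theta$ with $N\in\mathcal F$ and $a\in N^*\setminus N$, such that all realizations of $p$ in $N^*$ lie in $N$. Every model of size $\theta$ that contains $X$ is isomorphic to $N$ over $X$, and so has a proper extension with no new realization of $p$. A chain of $\theta^+$ such extensions gives a model of size $\theta^+$ that omits the nonalgebraic extension of $p$ to $N$. This contradicts the choice of $\theta$.\epf

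\begin{prop}\label{allsat}
Every $\kappa^+$-saturated model is saturated.
\end{prop}
\pf It suffices to show that if $N$ is $\chi$-saturated and $\kappa<\chi<|N|$, then $N$ is $\chi^+$-saturated. We may assume that $X\subseteq N$. If $M\ksst N$ is saturated of size $\chi$ and contains $X$, then $p$ is realized in $N\setminus M$. Indeed, apply Lemma~\ref{minimal}(2) to any $a\in N\setminus M$, and move $c$ into $N$ over $X''a$.

Suppose that $N$ omits the type of $a_0$ over such a model $M_0$. We construct increasing saturated $M_n\ksst N$ of size $\chi$, a tower of $\kappa$-models $X_n\supseteq X$, and elements $a_n$ with
$$a_n\perp_{X_n}M_n,\qquad a_{n+1}\equiv_{M_n}a_n,\qquad a_{n+1}\not\perp_{X_n}X_{n+1}.$$
Since $a_n\notin N$, Lemma~\ref{minimal}(2) gives $X''\gg X_n$ in $M_n$ and a realization $c\notin M_n$ of $p$ with $c\not\perp_{X''}a_n$. By Lemma~\ref{minimal}(1) we can move $c$ over $M_n$ to some $c'\in N$. Let $a_{n+1}$ be the image of $a_n$ under this move. Choose $M_{n+1}\supseteq M_nc'$ by Lemma~\ref{omit}(1), and $X_{n+1}\gg X''$ containing $c'$ by Lemma~\ref{large}(1).

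By Fact~\ref{basic}(2), a single element has the type of $a_n$ over $M_n$ for every $n$. This contradicts local character.\epf

We now drop all standing hypotheses.

\begin{thm}\label{catthm}
Let $\aec$ be an AEC with amalgamation and arbitrarily large models. If $\aec$ is categorical in some $\lambda\geq\lsn^{+\omega}$, then it is categorical in every cardinal $\chi\geq\min(\lambda,\beth_{(2^{\lsn})^+})$.
\end{thm}
\pf By amalgamation, embeddability in a common model is an equivalence relation on $\aec$. Each equivalence class is an AEC with amalgamation and joint embedding. A class that has a model of size at least $\min(\lambda,H)$ has one of size $\lambda$, so there is only one such class, and we may replace $\aec$ by it. Everything above then applies.

Models of size at least $\lambda$ are $\kappa^+$-saturated by Fact~\ref{vasey}, and models of size at least $H$ are $\kappa^+$-saturated by Lemma~\ref{omit}(2). By Proposition~\ref{allsat} all of these models are saturated, and saturated models of the same size are isomorphic.\epf

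A class with a model of size $H$ has arbitrarily large models, and $H>\lsn^{+\omega}$. So we obtain Shelah's categoricity conjecture for classes with amalgamation.

\begin{cor}
An AEC with amalgamation that is categorical in some cardinal at or above $\beth_{(2^{\lsn})^+}$ is categorical in every such cardinal.
\end{cor}

\begin{thebibliography}{99}

\bibitem{baldwinbk} J. T. Baldwin. \emph{Categoricity}. University Lecture Series 50, American Mathematical Society, 2009.

\bibitem{bakol} J. T. Baldwin and A. Kolesnikov. Categoricity, amalgamation, and tameness. \emph{Israel J. Math.} 170 (2009), 411--443.

\bibitem{bkv} J. T. Baldwin, D. Kueker and M. VanDieren. Upward stability transfer for tame abstract elementary classes. \emph{Notre Dame J. Formal Logic} 47 (2006), 291--298.

\bibitem{bhhkk} M. Bays, B. Hart, T. Hyttinen, M. Kes\"al\"a and J. Kirby. Quasiminimal structures and excellence. \emph{Bull. London Math. Soc.} 46 (2014), 155--163.

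\bibitem{bgkv} W. Boney, R. Grossberg, A. Kolesnikov and S. Vasey. Canonical forking in AECs. \emph{Ann. Pure Appl. Logic} 167 (2016), 590--613.

\bibitem{grva} R. Grossberg and M. VanDieren. Galois-stability for tame abstract elementary classes. \emph{J. Math. Logic} 6 (2006), 25--49.

\bibitem{grvacat} R. Grossberg and M. VanDieren. Shelah's categoricity conjecture from a successor for tame abstract elementary classes. \emph{J. Symbolic Logic} 71 (2006), 553--568.

\bibitem{hash} B. Hart and S. Shelah. Categoricity over $P$ for first order $T$ or categoricity for $\phi\in L_{\omega_1,\omega}$ can stop at $\aleph_k$ while holding for $\aleph_0,\dots,\aleph_{k-1}$. \emph{Israel J. Math.} 70 (1990), 219--235.

\bibitem{lie} M. J. Lieberman. Rank functions and partial stability spectra for tame abstract elementary classes. arXiv:1001.0624, 2010.

\bibitem{oaich} OpenAI. A CH obstruction to a prescribed categoricity threshold. Preprint, September 2026, \url{github.com/openai/math}.

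\bibitem{oaiev} OpenAI. Eventual categoricity for abstract elementary classes. Preprint, September 2026, \url{github.com/openai/math}.

\bibitem{sh87} S. Shelah. Classification theory for nonelementary classes I, parts A and B. \emph{Israel J. Math.} 46 (1983), 212--273.

\bibitem{sh394} S. Shelah. Categoricity for abstract classes with amalgamation. \emph{Ann. Pure Appl. Logic} 98 (1999), 261--294.

\bibitem{shbook} S. Shelah. \emph{Classification Theory for Abstract Elementary Classes}, volumes 1 and 2. College Publications, 2009.

\bibitem{shva} S. Shelah and S. Vasey. Categoricity and multidimensional diagrams. \emph{J. Eur. Math. Soc.} 26 (2024), 2301--2372.

\bibitem{vadown} S. Vasey. Downward categoricity from a successor inside a good frame. \emph{Ann. Pure Appl. Logic} 168 (2017), 651--692.

\bibitem{vasat} S. Vasey. Saturation and solvability in abstract elementary classes with amalgamation. \emph{Arch. Math. Logic} 56 (2017), 671--690.

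\bibitem{vastab} S. Vasey. Toward a stability theory of tame abstract elementary classes. \emph{J. Math. Logic} 18 (2018), 1850009.

\bibitem{vaspec} S. Vasey. The categoricity spectrum of large abstract elementary classes. \emph{Selecta Math.} 25 (2019), article 65.

\end{thebibliography}
\end{document}
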